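\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\sF}{\mathscr F}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fM}{\mathfrak M}
\newcommand{\ft}{\mathfrak t}
\newcommand{\barM}{\overline M}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}

\begin{document}
\title[Genus one via anticanonical pencils]{Genus one GW invariants of Calabi-Yau manifolds\\ via anticanonical pencils}
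\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a Calabi-Yau manifold be a fiber of a map $Z\to\PP^1$ whose fiber class is $c_1(Z)$. We express the derivative of its genus one Gromov-Witten potential, along the divisor swept out by sections, as a supertrace of genus zero invariants of $Z$. This applies to anticanonical pencils in varieties with no torus action and no positivity. When the anticanonical class is nef and the base locus is smooth, we integrate the identity to a closed formula of BCOV type, in every dimension and for any number of K\"ahler parameters. The formula for the quintic threefold is the case of $\PP^4$.
\end{abstract}
\maketitle

\section{Introduction}

The genus one Gromov-Witten (GW) invariants of the quintic threefold satisfy
\begin{equation}\label{quintic}
\sum_{d\ge1}N_{1,d}e^{dT}=\frac{25}{12}(T-t)-\ln\Big(I_0^{31/3}\,T'(t)^{1/2}\,(1-5^5e^t)^{1/12}\Big),
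\end{equation}
where $I_0$ is the holomorphic period and $T$ is the mirror map. This was predicted in \cite{BCOV} and proved by Zinger \cite{Zi}. Chang, Guo, Li and Zhou \cite{CGLZ} recovered it from mixed spin $P$-fields. Popa \cite{Po} treated complete intersections in projective space. Kim and Lho \cite{KL} reproved Popa's theorem using the wall-crossing of \cite{CK}, and gave a localization expression for toric ambient spaces. For the quintic in higher genus see \cite{GJR,CGL,CGYZ}. These works use a torus action on the ambient space and the positivity of the defining equations.

In this paper we use neither. Let $Z$ be a smooth projective variety of dimension $n$ with a morphism to $\PP^1$ whose fiber class $F$ equals $c_1(Z)$. A smooth fiber $Y$ is Calabi-Yau. For a curve class with $F\cdot\beta=1$, let
$$D_\beta=\ev_*[\barM_{0,1}(Z,\beta)]^\vir\in H^2(Z),\qquad \Gamma_\beta(\gamma)=\ev_{2*}\big(\ev_1^*\gamma\cap[\barM_{0,2}(Z,\beta)]^\vir\big).$$
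The operator $\Gamma_\beta$ preserves each $H^{p,q}(Z)$. Let $\mu$ act on $H^{p,q}(Z)$ by $p-n/2$. Our main result (Theorem \ref{main}) is the identity
\begin{equation}\label{trace}
\sum_{\beta_0+\beta_1=\beta}\big\langle D_{\beta_0}|_Y\big\rangle^Y_{1,\beta_1}=-\frac14\str\Big(\big(\mu^2-\frac n{12}\big)\Gamma_\beta\Big),
\end{equation}
where $\beta_1$ runs over the curve classes of $Y$, including $0$. The left side consists of genus one invariants of $Y$, weighted by counts of sections. The right side has genus zero.

Such a $Z$ arises by resolving a pencil of anticanonical divisors in a variety $X$. We draw two consequences.
\begin{enumerate}
\item With no positivity assumption on $-K_X$, we get a recursion for the genus one invariants of $Y$ (Corollary \ref{rec}). It determines all of them if some member of the pencil supports an ample divisor and its components cut $Y$ in distinct smooth connected divisors.
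\item If $-K_X$ is nef and the base locus is smooth, we get a closed formula in terms of the small quantum cohomology of $X$ (Theorem \ref{closed}). For threefolds it is the BCOV formula \eqref{BCOV}, with the discriminant given by characteristic polynomials of $c_1(X)*$.
\end{enumerate}
The variety $X$ need not be Fano, and its quantum cohomology need not be semisimple. Thus the closed formula covers every general Calabi-Yau complete intersection of base point free divisors in any smooth projective variety. The identity \eqref{trace} also covers every Calabi-Yau double cover of a smooth projective variety, and the Horrocks-Mumford quintic, whose equation is not nef.

We do not treat Calabi-Yau manifolds that lie in no such pencil. We also do not compare our formula with the analytic torsion of a mirror family.

The proof evaluates one Virasoro constraint of $Z$ on the genus one maps of degree one over $\PP^1$. Four types of curves contribute, which we call A, B, C and D. Type A carries the invariants of $Y$, and type B is a loop. The idea that counting sections of an anticanonical pencil produces the mirror map of the fiber is due to Seidel \cite{Se1,Se2}, who also computed such counts for the quintic by quantum Lefschetz.

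The paper is organized as follows. In \S2 we construct $Z$, state the constraint and define the four types. In \S3 we apply the genus zero mirror theorem to $Z$. In \S4 we express traces through determinants of hypergeometric series. In \S5 and \S6 we compute the contributions of the four types; these two sections do not depend on \S3 and \S4. In \S7 we add them up, and \S8 contains examples. The Appendix gives a direct proof of the constraint.

\medskip
Notations: Cohomology has complex coefficients and curve classes are taken modulo torsion. We write $\str$ for the supertrace, and $\pi\colon\cC\to M$ for a universal curve with relative dualizing sheaf $\omega$. Line bundles and their first Chern classes share a symbol. We fix $n\ge 2$ and put
$$a=2-\tfrac n2,\qquad H_{\le j}=H^j\oplus H^{j-2}\oplus\cdots,\qquad H_{[c]}=\textstyle\bigoplus_{p-q=c}H^{p,q}.$$

\section{Anticanonical fibrations and the Virasoro set-up}

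\subsection{Anticanonical fibrations}\label{fib}
We call $Z\to\PP^1$ an \emph{anticanonical fibration} if $Z$ is smooth projective and $c_1(Z)$ is the fiber class $F$.

Let $X$ be smooth projective of dimension $n$, and put $L=-K_X$. Let $Y,Y'\in|L|$ have no common component. Suppose that $Y$ is smooth and that $Y'|_Y=B_1+\dots+B_r$ with each $B_i$ smooth. Blow up $B_1$, then blow up $B_2$ inside the proper transform of $Y$, and so on. At each step the proper transform of $Y$ is anticanonical and isomorphic to $Y$. The pullback of $Y'$ minus the exceptional divisor is again effective and anticanonical. After $r$ steps these two divisors are disjoint. So they define an anticanonical fibration $Z\to\PP^1$ with fiber $Y$.

\subsection{The constraint}
Let $Z$ be any smooth projective variety of dimension $n$, and let $c_1(Z)\cdot\beta=1$. Then $M=\barM_{1,0}(Z,\beta)$ has virtual dimension one. Put
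$$M'=\barM_{0,2}(Z,\beta)\ \sqcup\coprod_{g_1+g_2=1,\ \beta_1+\beta_2=\beta}\barM_{g_1,1}(Z,\beta_1)\times\barM_{g_2,1}(Z,\beta_2).$$
Let $[\Delta]_p$ be the component of the diagonal class in $H^{p,*}(Z)\otimes H^{n-p,*}(Z)$, pulled back to $M'$.

\begin{theo}\label{L1}
We have
\begin{equation}\label{eL1}
\int_{[M]^\vir}\pi_*\Big(\big(c_1(Z)+a\omega\big)^2-\frac{\omega^2}4\Big)+\frac12\sum_p\Big(\big(p-\frac n2\big)^2-\frac14\Big)\int_{[M']^\vir}[\Delta]_p=0.
\end{equation}
\end{theo}

This is the $L_1$ constraint of Eguchi, Hori, Xiong and Katz \cite{EHX}, in genus one and without insertions. For earlier work in genus one see \cite{Liu,GZZ}. A proof of the whole Virasoro conjecture is given in the recent preprint \cite{Vir}, so Theorem \ref{L1} is not new. We prove it in the Appendix in order not to depend on that preprint.

\subsection{Types A, B, C and D}
Now let $Z\to\PP^1$ be an anticanonical fibration, with smooth fiber $Y$ over $\infty$. A map in $M$ has exactly one component dominating $\PP^1$, and this component is a section. So the minimal genus one subcurve lies in a fiber. The position of this fiber is a morphism
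$$b\colon M\longrightarrow\barM_{1,0}(\PP^1,1)=\PP^1\times\barM_{1,1}\longrightarrow\PP^1.$$
We consider four virtual divisors on $M$.

Type A: the fiber $b^{-1}(\infty)$.

Type B: the curve has a nonseparating node.

Type C: the curve has a separating node whose rational side contains the section.

Type D: the curve has a separating node whose rational side lies in a fiber.

\noindent We denote their degrees on $[M]^\vir$ by $\mathsf A,\mathsf B,\mathsf C,\mathsf D$.

\section{Genus zero mirror theorem}

In \S3 and \S4 we assume that $L$ is nef, and that $Y,Y'\in|L|$ are smooth and meet transversally in $B$, which may be empty. Then $Z=\mathrm{Bl}_BX$ is a hypersurface $i\colon Z\to V=X\times\PP^1$ of class $L+F$.

\subsection{Review of the mirror theorem}
Let $q^\beta$ be the Novikov variables of $X$, and let $\theta q^\beta=(L\cdot\beta)q^\beta$. Let $U$ be small quantum multiplication by $L$. Put
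\begin{equation}\label{J}
J_\gamma=\sum_\beta q^\beta J_{\gamma,\beta}=\gamma+\sum_{\beta\ne0}q^\beta\,\ev_{2*}\Big(\frac{\ev_1^*\gamma}{z-\psi_2}\cap[\barM_{0,2}(X,\beta)]^\vir\Big).
\end{equation}
The quantum differential equation reads $(L+z\theta)J_\gamma=J_{U\gamma}$. Let $y$ be the Novikov variable of $\PP^1$. For $\gamma\in H^k(X)$ and $j\in k+2\mathbb Z_{\ge0}$, define the $H^*(V)$-valued series
$$K^j_\gamma=\sum_{\beta}\sum_{l\ge0}q^\beta y^lJ_{\gamma,\beta}\,\frac{\prod_{m=1}^{L\cdot\beta+l+(j-k)/2}(L+F+mz)}{\prod_{m=1}^l(F+mz)^2}.$$
We extend this to $\gamma\in H_{\le j}(X)$ linearly over the Novikov ring. The series $K^j_\gamma$ is homogeneous of degree $j$ if $\deg z=\deg y=2$ and $\deg q^\beta=0$. In particular
$$K^0_1=I_0(q)\Big(1+\frac{\ft}z+O(z^{-2})\Big),\qquad \ft=\ft_0+\ft_2,\qquad \ft_0=y(1+\theta\ln I_0),$$
where $\ft_2\in H^2(V)$ does not depend on $y$. We call $\tau=\ft_2|_{F=0}\in H^2(X)$ the mirror map.

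Let $J^Z_\alpha$ be the series \eqref{J} of $Z$ at the point $\ft$. This means that we multiply it by $e^{\ft/z}$, and give a curve class $\beta$ of $Z$ with image $(\bar\beta,l)$ in $V$ the weight $Q^\beta=q^{\bar\beta}y^le^{\ft_2\cdot\beta}$. Let $J^\tw_\alpha$ be the same series for the theory of $V$ twisted by the Euler class of $\cO(L+F)$, in the nonequivariant limit.

\begin{theo}[{\cite[Theorem 2]{CG}, \cite[Theorem 1.1]{Co}}]\label{QL}
For $\gamma\in H^k(X)$, the series $K^k_\gamma$ lies in the module $\mathcal T$ freely generated by the $J^\tw_\alpha$, $\alpha$ in a basis of $H^*(V)$, over the power series in $q,y$ with coefficients in $\CC[z]$. Moreover $i^*J^\tw_\alpha=J^Z_{i^*\alpha}$.
\end{theo}

In the language of \cite{CG}, $\mathcal T$ is the tangent space to the twisted cone at the hypergeometric modification of the $J$-function of $V$. The series $K^k_\gamma$ is the derivative of this modification in the direction $\gamma$.

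\subsection{Application to the pencil}
Put $\hat L=L+z\theta$ and $\hat F=F+zy\partial_y$. Comparing coefficients, and using $F^2=0$, we get for $\gamma\in H^k(X)$
\begin{equation}\label{rel}
K^{j+2}_\gamma=\Big(\hat L+\hat F+\frac{j+2-k}2z\Big)K^j_\gamma,\qquad \hat LK^j_\gamma=K^{j+2}_{U\gamma},\qquad \hat F^2K^j_\gamma=yK^{j+2}_\gamma.
\end{equation}
The second relation uses that the $q^\beta$-term of $U$ has degree $2-2L\cdot\beta$. The operators $\hat L,\hat F$ preserve $\mathcal T$, so all $K^j_\gamma$ lie in $\mathcal T$.

Write $J^\tw_\alpha=\alpha+R\alpha/z+O(z^{-2})$, and define $R^Z$ in the same way. Then $i^*R=R^Zi^*$. On $\mathcal T/z\mathcal T=H^*(V)$ the operators $\hat F$ and $\hat L$ act as $F+y\partial_yR$ and $L+\theta R$. By the quantum differential equation, these are the quantum multiplications by $\tilde F=F+\ft_0$ and $\tilde L=L+\theta\ft$. We apply \eqref{rel} to $K^0_1=I_0J^\tw_1$ and reduce modulo $z$. This gives
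\begin{equation}\label{quad}
\tilde F*\tilde F=y(\tilde L+\tilde F),
\end{equation}
in the twisted theory and hence on $Z$.

The $H^2$-component of $F*F$ on $Z$ is $\sum_{F\cdot\beta=1}Q^\beta D_\beta$, and $F|_Y=0$. So \eqref{quad} gives the first identity in
\begin{equation}\label{DG}
\sum_{F\cdot\beta=1}Q^\beta D_\beta|_Y=y(L+\theta\tau)|_Y,\qquad \sum_{F\cdot\beta=1}Q^\beta\Gamma_\beta=y\big(R^Z_1-1-\theta\ln I_0\big).
\end{equation}
The second follows from the definition of $R^Z$. Here and below, $R_1$ and $R^Z_1$ are the coefficients of $y^1$. They preserve Hodge types.

\section{$K$-series and $W$-series}

\subsection{Reduction to the twisted theory}
The map $i^*$ is in general neither injective nor surjective. This does not affect the traces we need.

\begin{lemm}\label{same}
For all $p,q$ we have $\tr(R^Z_1|H^{p,q}(Z))=\tr(R_1|H^{p,q}(V))$.
\end{lemm}

\begin{proof}
Let $\sum R_{\beta,l}q^\beta y^l$ be the operator induced on $\ker i^*$, or on $\operatorname{coker}i^*$. It suffices to show that $R_{\beta,l}=0$ for $l\ge1$. We use induction on $\beta$. Let $\rho\colon Z\to X$ be the blow-down.

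At $q=0$ we have $\ft=y$. For $\gamma\in H^*(X)$ we then have $J^\tw_\gamma=\gamma K^0_1$ and $J^\tw_{F\gamma}=\gamma(\hat F-y)K^0_1$. Expanding in $1/z$ gives
$$R(\gamma+F\gamma')=y(\gamma+L\gamma')=y\,\rho_*i^*(\gamma+F\gamma'),$$
which vanishes on $\ker i^*$. On $Z$, only degree $l$ covers of the fibers of the exceptional divisor $E\to B$ contribute at $q=0$. Their two-point class has dimension $n-1+l$ and is supported on $E\times_BE$. So it vanishes for $l\ge2$. For $l=1$ it is $[E\times_BE]$, which acts as $\rho^*\rho_*-1$. Hence $R^Z=y\rho^*\rho_*$, and this induces zero on the cokernel.

Now let $\beta\ne0$. By associativity, \eqref{quad} gives the operator identity
$$(F+y\partial_yR)^2=y\big(L+F+(\theta+y\partial_y)R\big).$$
Take the coefficient of $q^\beta y^{l+1}$ with $l\ge1$. The terms quadratic in $R$ vanish by induction, so
$$(l+1)(FR_{\beta,l+1}+R_{\beta,l+1}F)=(L\cdot\beta+l)R_{\beta,l}.$$
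For large $l$ we have $R_{\beta,l}=0$ for degree reasons. Since $L\cdot\beta+l>0$, descending induction on $l$ finishes the proof.
\end{proof}

\subsection{Definition of $W$-series}
For $\gamma\in H^k(X)\subset H_{\le j}(X)$ put
$$\Phi^j(\gamma)=K^j_\gamma\big|_{y=F=0,\ z=1}=\sum_\beta q^\beta J_{\gamma,\beta}\big|_{z=1}\prod_{m=1}^{L\cdot\beta+(j-k)/2}(L+m).$$
Thus $\Phi^0(1)=I_0(1+\tau+\cdots)$. Composing $\Phi^j$ with the projection onto $H_{\le j}(X)$ gives an endomorphism of $H_{\le j}(X)$. We define
\begin{equation}\label{W}
W_j=\frac{\det\big(\Phi^j\,|\,H_{\le j}(X)\big)}{\det\big(\Phi^j\,|\,H_{\le j}(X)\big)|_{q=0}},\qquad \Delta_c=\det\big(1-U\,|\,H_{[c]}(X)\big).
\end{equation}
We have $W_0=I_0$, and $W_j=1$ for $j<0$.

\subsection{Calculation of the traces}

\begin{prop}\label{minors}
We have
\begin{align*}
\tr(R^Z_1|H_{\le j}(Z))&=\dim H_{\le j}(X)+\theta\ln(W_j/W_{j-2}),\\
\tr(R^Z_1|H_{[c]}(Z))&=\dim H_{[c]}(X)-\theta\ln\Delta_c.
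\end{align*}
\end{prop}

\begin{proof}
By Lemma \ref{same} we may work on $V$. Fix a Hodge-homogeneous basis of $H^*(X)$, and write $k=\deg\gamma$. Consider the family
$$\mathcal K_j=\{K^j_\gamma:\gamma\in H_{\le j}(X)\}\cup\{\hat FK^{j-2}_\gamma:\gamma\in H_{\le j-2}(X)\}.$$
Its members have degree $j$, so they are combinations of the $J^\tw_\alpha$ with $\alpha\in H_{\le j}(V)$. Let $P_j$ be the square matrix of coefficients, at $z=1$.

We claim that $\det P_j$ does not depend on $y$. By \eqref{rel},
\begin{align}
K^j_{(1-U)\gamma}-\hat FK^{j-2}_\gamma&=\tfrac{j-k}2\,zK^{j-2}_\gamma&&(k\le j-2),\label{lower}\\
\hat FK^{j-2}_{(1-U)\gamma}&=\tfrac{j-2-k}2\,z\hat FK^{j-4}_\gamma+yK^{j-2}_\gamma&&(k\le j-4).\notag
\end{align}
Also $H_{\le j}=H^j\oplus(1-U)H_{\le j-2}$, as one sees at $q=0$. So at $z=1$, row operations whose determinant is independent of $y$ turn $\mathcal K_j$ into
$$\{K^j_\gamma:\gamma\in H^j\}\cup\{\hat FK^{j-2}_\gamma:\gamma\in H^{j-2}\}\cup\mathcal K_{j-2}.$$
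The matrix of this family is block triangular. One diagonal block is $P_{j-2}$. The other has entries of degree zero, which cannot involve $y$. The claim follows by induction on $j$.

Now set $z=1$ and project all series onto $H_{\le j}(V)$. The matrix of the $J^\tw_\alpha$ is unitriangular at $y=0$. Its $y$-linear term is block triangular, with diagonal part $R_1$. By the claim,
$$\tr(R_1|H_{\le j}(V))=\partial_y\ln\det\mathcal K_j\big|_{y=0}.$$
The right side is the sum, over the rows, of the coefficient of each row in its own $y$-derivative. Write $\bar K=K|_{y=0}$. Modulo $y^2$ the rows are
$$K^j_\gamma=\bar K^j_\gamma+y(1-2F)\bar K^{j+2}_\gamma,\qquad \hat FK^{j-2}_\gamma=F\bar K^{j-2}_\gamma+y(1-F)\bar K^j_\gamma.$$
For rows of the first kind we may compute modulo $F$. We have $\Phi^{j+2}(\gamma)=(\theta+L+\frac{j+2-k}2)\Phi^j(\gamma)$, and $L$ is nilpotent. So these rows contribute
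$$e_j:=\theta\ln W_j+\sum_{\gamma\in H_{\le j}}\frac{j+2-k}2.$$
In a row of the second kind, the term $\bar K^j_\gamma$ is another row and contributes nothing. The terms $-F\bar K^j_\gamma$ contribute $-e_{j-2}$. The sum $e_j-e_{j-2}$ is the first formula.

All maps above preserve $p-q$, so the same formula holds on each $H_{[c]}$. Take $j\ge2n+2$ with $j\equiv c\pmod 2$. Then \eqref{lower} gives $\Phi^j((1-U)\gamma)=\frac{j-k}2\Phi^{j-2}(\gamma)$ on all of $H_{[c]}(X)$. So the ratio of the two determinants is a constant times $\Delta_c^{-1}$. This is the second formula.
\end{proof}

\section{Curves of Type A}

We return to an arbitrary anticanonical fibration and a class with $F\cdot\beta=1$.

\begin{lemm}\label{A1}
We have $\mathsf A=\sum_{\beta_0+\beta_1=\beta}\langle D_{\beta_0}|_Y\rangle^Y_{1,\beta_1}$.
\end{lemm}

\begin{proof}
Let $\fM$ be the stack of degree one maps from prestable genus one curves to $\PP^1$. Let $\fM_\infty$ be its fiber over $\infty$ under $b$. Attaching a contracted genus one curve defines a finite surjection
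$$\fM_{0,1}(\PP^1,1)\times\fM_{1,1}\longrightarrow\fM.$$
The source is smooth and irreducible of dimension two. The map is an isomorphism over the open substack $\barM_{1,0}(\PP^1,1)$. Hence $\fM$ and $\fM_\infty$ have their expected dimensions, and $[\fM_\infty]$ is the pushforward of the fundamental class of its preimage $\mathfrak G$.

The relative tangent complex of $M\to\fM$ is $R\pi_*f^*[T_Z\to T_{\PP^1}]$, where $f$ is the universal map. We check that it has amplitude $[0,1]$ over $\fM_\infty$. Let $C_1\subset C$ be the minimal genus one subcurve. Then $H^1(C,f^*T_{\PP^1})=H^1(C_1,f^*T_{\PP^1})$. The group $H^1(C,f^*T_Z)$ surjects onto this, because $f(C_1)\subset Y$ and $Z\to\PP^1$ is smooth along $Y$.

So $b^*[\infty]\cap[M]^\vir$ is the virtual pullback of $[\fM_\infty]$. Virtual pullback commutes with proper pushforward \cite{Ma}. Hence $\mathsf A$ is the virtual degree of $M\times_{\fM}\mathfrak G$. A lift to $Z$ of the constant map to $\infty$ is a map to $Y$. Therefore, compatibly with obstruction theories,
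$$M\times_{\fM}\mathfrak G=\coprod_{\beta_0+\beta_1=\beta}\barM_{0,1}(Z,\beta_0)\times_Z\barM_{1,1}(Y,\beta_1).$$
Its virtual degree is the stated sum.
\end{proof}

\begin{lemm}\label{A2}
We have $\int_{[M]^\vir}\pi_*(F\omega)=2\mathsf A$.
\end{lemm}

\begin{proof}
The class $\pi_*(F\omega)$ is $c_1$ of $R\pi_*\big((\cO(F)-\cO)\otimes(\omega-\cO)\big)$. This does not change when we contract rational components on which $\cO(F)$ is trivial. So the class is pulled back from $\barM_{1,0}(\PP^1,1)$. There the universal curve has two components. On the rational one, $\omega=-2F+(F+b^*[\infty])$. On the elliptic one, $F=b^*[\infty]$ and $\omega$ has fiber degree one. Each component contributes $b^*[\infty]$.
\end{proof}

\section{Curves of Types B, C and D}

Let $\lambda$ be the Hodge class. On the stack of prestable genus one curves, $12\lambda$ is the divisor of nonseparating nodes. Also $\omega-\pi^*\lambda$ is the sum, over the separating nodes, of their rational sides. By the splitting axiom,
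\begin{equation}\label{BCD}
\mathsf B=\frac12\str\Gamma_\beta,\qquad \int_{[M]^\vir}\pi_*(F\omega)=\frac{\mathsf B}{12}+\mathsf C,\qquad\int_{[M]^\vir}\pi_*(\omega^2)=-\mathsf C-\mathsf D.
\end{equation}
Since $c_1(Z)^2=F^2=0$, the first term of \eqref{eL1} is
\begin{equation}\label{first}
2a\Big(\frac{\mathsf B}{12}+\mathsf C\Big)-\Big(a^2-\frac14\Big)(\mathsf C+\mathsf D).
\end{equation}

Next we compute the second term. The component $\barM_{0,2}(Z,\beta)$ of $M'$ contributes $\frac12\str((\mu^2-\frac14)\Gamma_\beta)$. At a separating node, the rational side has $F$-degree $e\in\{0,1\}$ and virtual dimension $n-2+e$. It pairs only with classes for which $p-n/2=e-a$. So the second term of \eqref{eL1} is
\begin{equation}\label{second}
\frac12\str(\mu^2\Gamma_\beta)-\frac{\mathsf B}4+\Big((1-a)^2-\frac14\Big)\mathsf C+\Big(a^2-\frac14\Big)\mathsf D.
\end{equation}

\section{A+B+C+D}

\subsection{The trace formula}
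By Theorem \ref{L1}, the sum of \eqref{first} and \eqref{second} is zero. Type D cancels, and we are left with
$$\mathsf C=\frac{n-1}{12}\,\mathsf B-\frac12\str(\mu^2\Gamma_\beta).$$
By Lemma \ref{A2} and \eqref{BCD},
$$2\mathsf A=\frac{\mathsf B}{12}+\mathsf C=\frac n{24}\str\Gamma_\beta-\frac12\str(\mu^2\Gamma_\beta).$$
With Lemma \ref{A1}, this proves the following.

\begin{theo}\label{main}
The identity \eqref{trace} holds for every anticanonical fibration $Z\to\PP^1$, every smooth fiber $Y$, and every class $\beta$ with $F\cdot\beta=1$.
\end{theo}

For $Y\subset X$ and $0\ne\beta\in H_2(X)$, let $N_{1,\beta}$ be the sum of the genus one invariants of $Y$ over the classes mapping to $\beta$. Recall that in degree zero $\langle D\rangle^Y_{1,0}=-\frac1{24}\int_YD\,c_{n-2}(Y)$.

\begin{coro}\label{rec}
Let $X$ be any smooth projective variety, and let $Y$ and $Y_1+\dots+Y_r$ be effective anticanonical divisors. Suppose that $Y$ is smooth and that the $B_i=Y_i|_Y$ are distinct, smooth and connected divisors of $Y$. Let $Z$ be as in \S\ref{fib}. Then \eqref{trace} expresses each $(Y_i\cdot\beta)N_{1,\beta}$ through genus zero invariants of $Z$, the class $c_{n-2}(Y)$, and the $N_{1,\beta'}$ of lower degree. If some linear combination of the $Y_i$ is ample, this recursion determines every $N_{1,\beta}$.
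\end{coro}

\begin{proof}
The exceptional divisors restrict on $Y$ to the classes $Y_i|_Y$. So the image in $H_2(Z)$ of a class of $Y$ is determined by its image in $H_2(X)$, and we use one symbol for both. Let $\ell_i$ be the fiber of $Z\to X$ over a general point of $B_i$. Apply \eqref{trace} to the class $\beta+\ell_i$.

If $\beta_0$ is not contracted in $X$, then $\beta_1$ has lower degree than $\beta$. Otherwise $\beta_1=\beta$ and $\beta_0=\ell_i$. The class $D_{\ell_i}|_Y$ is represented by a divisor supported on $\bigcup B_j$. Over a general point of $B_j$, the fiber of $Z\to X$ is an unobstructed line of class $\ell_j$. So this divisor is $B_i$, and the corresponding term is $(Y_i\cdot\beta)N_{1,\beta}$.
\end{proof}

\subsection{The closed formula}
Put
$$\sF_1(qe^\tau)=\sum_{\beta\ne0}N_{1,\beta}\,q^\beta e^{\tau\cdot\beta},\qquad\sF^0_1(q)=\sum_{\beta\ne0,\ L\cdot\beta=0}N_{1,\beta}\,q^\beta.$$
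If $X$ is Fano then $\sF^0_1=0$. Let $\epsilon_c\in\{0,1\}$ be the parity of $n-c$.

\begin{theo}\label{closed}
Let $X$ be a smooth projective variety of dimension $n$ with $-K_X$ nef. Let $Y$ be a smooth anticanonical divisor which meets another one transversally. With $W_j$ and $\Delta_c$ as in \eqref{W}, we have
\begin{align*}
\sF_1(qe^\tau)-\sF^0_1(q)={}&\frac1{24}\int_Y\tau\,c_{n-2}(Y)+\frac{\chi(Y)}{24}\ln I_0-\sum_{j=0}^{n-3}(-1)^j\ln W_j-\frac{(-1)^n}2\ln W_{n-2}\\
&+\sum_c(-1)^c\,\frac{3c^2+3\epsilon_c-n}{48}\,\ln\Delta_c.
\end{align*}
\end{theo}

By Bertini's theorem, the hypothesis holds for every smooth $Y\in|-K_X|$ when $-K_X$ is base point free. In particular it holds when $X$ is itself an anticanonical fibration. The theorem is then the integrated form of \eqref{trace}.

\begin{proof}
Multiply \eqref{trace} by $Q^\beta/y$ and sum over $\beta$. By \eqref{DG} and the divisor equation,
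\begin{equation}\label{sum}
\theta\,\sF_1(qe^\tau)-\frac1{24}\int_Y(L+\theta\tau)\,c_{n-2}(Y)=-\frac14\str\Big(\big(\mu^2-\frac n{12}\big)\big(R^Z_1-1-\theta\ln I_0\big)\Big).
\end{equation}
The Libgober-Wood identity \cite{LW} states that $\str(\mu^2-\frac n{12})=\frac16\int_Zc_1c_{n-1}$. Here this equals $\frac16\chi(Y)$, which gives the term with $\ln I_0$.

On $H^{p,q}$ put $k=p+q$ and $c=p-q$, so that $\mu=\frac12(k-n+c)$. The operator $R^Z_1$ is real, so its traces on $H^{p,q}$ and $H^{q,p}$ are conjugate. The cross term $\frac12(k-n)c$ of $\mu^2$ therefore contributes a purely imaginary series. All other terms of \eqref{sum} are real, so this series vanishes. Thus we may replace $\mu^2-\frac n{12}$ by
$$\Big\lfloor\frac{(n-k)^2}4\Big\rfloor+\frac{3c^2+3\epsilon_c-n}{12}.$$
By Proposition \ref{minors}, the second summand gives the terms with $\Delta_c$, up to a constant.

For the first summand let $t_k=\tr(R^Z_1|H^k(Z))$. The operator $R^Z_1$ is self-adjoint, so $t_k=t_{2n-k}$. By Proposition \ref{minors}, $t_k=\theta\ln(W_kW_{k-4}/W_{k-2}^2)$ up to a constant. Summing by parts, we get up to a constant
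$$\sum_k(-1)^k\Big\lfloor\frac{(n-k)^2}4\Big\rfloor t_k=4\sum_{j\le n-3}(-1)^j\theta\ln W_j+2(-1)^n\theta\ln W_{n-2}.$$
So $\theta$ of the difference of the two sides of the theorem is a constant. Hence the difference contains only monomials with $L\cdot\beta=0$. Modulo the monomials with $L\cdot\beta>0$, we have $\tau=0$ and $W_j=\Delta_c=1$, because the matrices in \eqref{W} become triangular with constant diagonal. So the difference is zero.
\end{proof}

\section{Examples}

\subsection{Threefolds}
Let $n=4$, $h^{1,0}(X)=h^{2,0}(X)=h^{3,0}(X)=0$ and $h=b_2(X)$. Write $q^\beta=e^{t\cdot\beta}$ and $T=t+\tau$. For a divisor $D$ we have $\Phi^2(D)=(D+\partial_D)\Phi^0(1)$, and $\Phi^2(1)=\Phi^0(1)+\Phi^2(L)$. So $W_2=I_0^{h+1}\det(\partial T/\partial t)$. Also $W_1=1$, and $\Delta_{-c}=\Delta_c$ by Poincar\'e duality. Theorem \ref{closed} becomes
\begin{equation}\label{BCOV}
\sF_1-\sF^0_1=\frac1{24}\int_Y(T-t)\,c_2(Y)-\frac12\ln\Big(I_0^{\,3+h-\chi(Y)/12}\,\det\frac{\partial T}{\partial t}\cdot\Big(\frac{\Delta_0\Delta_1}{\Delta_2^4}\Big)^{1/6}\Big).
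\end{equation}
This has the form predicted in \cite{BCOV}, with the holomorphic ambiguity fixed.

For $X=\PP^4$ with hyperplane class $H$, we have $h=1$, $\chi(Y)=-200$, $\int_YHc_2(Y)=50$, $\Delta_0=1-5^5e^t$ and $\Delta_1=\Delta_2=1$. So \eqref{BCOV} is exactly \eqref{quintic}.

For a non-Fano example, let $X$ be a product of two general rational elliptic surfaces. Then $Y$ is Schoen's threefold, and
$$\Delta_1=\Delta_2=1,\qquad \Delta_0=\prod_{i,j=1}^{12}(1-u_i-u'_j),$$
where $u_i$ and $u_j'$ are the eigenvalues of $c_1*$ on the two factors.

\subsection{Double covers}
Let $S$ be any smooth projective variety, and let $f\in H^0(-2K_S)$ have smooth zero locus. Take the $\PP^2$-bundle over $S$ with fiber coordinates $x_0,x_1\in H^0(\cO(1))$ and $x_2\in H^0(\cO(1)\otimes K_S)$. The hypersurface $X=\{x_0x_1=fx_2^2\}$ is smooth, and $-K_X=\cO(1)$. The divisor $Y=\{x_0=x_1\}$ is the double cover of $S$ branched along $f=0$. It meets $\{x_0=-x_1\}$ transversally in the ramification divisor. So Theorem \ref{main} applies to $Y$. If $-K_S$ is nef, then so is $-K_X$, and Theorem \ref{closed} applies too.

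\subsection{The Horrocks-Mumford quintic}
Let $X$ be the blow-up of $\PP^4$ along a general Horrocks-Mumford abelian surface. The proper transform $Y$ of a general quintic through the surface is a smooth anticanonical divisor. Two such divisors meet in the linked surface of degree $15$, which is smooth \cite{Au}. So Theorem \ref{main} applies, and so does Corollary \ref{rec} with $r=1$. Here $-K_X$ is not nef, since it has degree $-1$ on the $6$-secant lines of the surface.

\appendix
\section{A direct proof of Theorem \ref{L1}}

The idea is to twist the cotangent complex of $M$ by a line bundle of degree zero on the curve, and to differentiate twice in that line bundle. The cocycles that appear are of the kind studied by Beilinson and Schechtman \cite{BS}.

Moduli stacks carry their quasi-smooth derived structures \cite{STV}, and fiber products are derived. We use Grothendieck duality in the following form. A proper quasi-smooth DM stack $N$ of virtual dimension $d$ has dualizing complex $K_N[d]$, where $K_N=\det\LL_N$. The trace maps, such as $\tr\colon H^d(N,K_N)\to\CC$, are compatible with composition and base change.

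\subsection{Virtual classes in Hodge cohomology}
Let $\LL$ be a perfect complex of amplitude $[-1,0]$ and rank $d$. Locally $\LL=[E^{-1}\to E^0]$, and the wedge product with $\det E^{-1}$ defines
$$\kappa\colon\Lambda^d\LL\to\det\LL.$$
On the smooth stack of all such complexes, $\kappa$ maps a complex in degrees $\le0$ to a line bundle. So it is determined on the dense open locus where $\LL$ is a vector bundle, and the local maps glue. The same argument shows the following. If $\LL'$ is the cone of a map $u$ from a vector bundle of rank $d$ to $\LL$, then
\begin{equation}\label{cone}
\kappa(1)=\kappa\circ\Lambda^du\quad\text{as sections of }\det\LL'.
\end{equation}

\begin{lemm}\label{hodge}
Let $N$ be $M$ or $M'$, of virtual dimension $d$. Let $N\to S$ be a map to a smooth projective variety, and let $\gamma\in H^d(S,\Omega^d)$. Then $\tr\kappa(\gamma)=\int_{[N]^\vir}\gamma$.
\end{lemm}

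\begin{proof}
We first embed $N$ in a separated smooth DM stack $A$ over $S$. Choose a vector bundle on $N$ on which the stabilizers act faithfully, and a map to a projective space which is finite on the coarse space. The frame bundle is affine over this projective space. By Serre vanishing it embeds in a $GL$-equivariant vector bundle. Its orbits are closed and have finite stabilizers, so it lies in the stable locus. Let $A$ be the product of $S$ with the quotient of that locus.

Let $\mathcal N$ be the normal bundle of $N$ in $A$, of rank $m$. By duality, $\det\mathcal N^\vee\to\Omega^m_A|_N$ defines a class $\eta\in H^m_N(A,\Omega^m_A)$. The definition of $\kappa$ gives $\tr\kappa(\gamma)=\int_A\eta\gamma$. The class $\eta$ commutes with pullback along maps of smooth stacks.

Consider the derived deformation of $A$ to $\mathcal N$ over $\PP^1$ \cite{KR}. It contains $N\times\PP^1$, and it contains the classical deformation to the normal cone. Resolve the latter so that its special fiber $\sum m_iD_i$ has smooth components, and pull $N\times\PP^1$ back to the resolution. The special and general fibers have the same class in $H^1(\Omega^1)$. Hence
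$$\int_A\eta\gamma=\sum_im_i\int_{D_i}\eta_i\gamma,$$
where $\eta_i$ is the pullback of the class of the zero section of $\mathcal N|_{D_i}$ by the tautological section. Both this class and $\gamma$ lift to the Hodge filtration of the de Rham complex. So $\int_{D_i}\eta_i\gamma$ is the topological integral of $\gamma$ over the localized Euler class. Finally, $\sum m_i[D_i]$ pushes forward to the normal cone, so the sum is $\int_{[N]^\vir}\gamma$.
\end{proof}

For $N=M$ the lemma applies to the Chern class of any line bundle, since this is a rational combination of classes pulled back from projective spaces. In particular it applies to the first term of \eqref{eL1}, which is a combination of Chern classes of Deligne pairings.

\subsection{Twisting the cotangent complex}
Put $r=n-1$ and $L=\det f^*T_Z$. Note that $r+2a=3$. Let
$$\cG=\mathrm{cone}(f^*\Omega_Z\to\Omega_\pi)\otimes\omega.$$
This complex has rank $-r$ and determinant $L\otimes\omega^{1-r}$, and $\LL_M=R\pi_*\cG$. For a line bundle $\xi$ in the second order neighborhood of $\cO$ in the relative Picard stack, put
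$$\LL_\xi=R\pi_*(\cG\otimes\xi^{-1}),\qquad\cE=\xi\otimes\det\LL_\xi\otimes K_M^{-1}.$$
Since $\LL_\xi$ has rank one, scalar automorphisms of $\xi$ act trivially on $\cE$. So $\cE$ descends to $\cC\times_M\mathrm{Pic}^0$, near the zero section. Let $\cV$ be the vector bundle on $\cC$ of $2$-jets of sections of $\cE$ in the direction of $\mathrm{Pic}^0$. Let $S_0\colon\cV\to\cO$ be evaluation at $\xi=\cO$.

By adjunction, $\kappa\colon\LL_\xi\to\det\LL_\xi$ gives a map $\cG\to\cV\otimes K_M\otimes\omega[1]$. Taking traces, we get a functional
\begin{equation}\label{nu}
\nu\colon H^1(\cC,\cG\otimes\cV^\vee)\to\CC,\qquad\nu(\varphi\otimes S_0)=\tr\kappa(\varphi)\quad\text{for }\varphi\in H^1(\cC,\cG)=H^1(M,\LL_M).
\end{equation}
The bundle $\cV$ depends only on the curve and on $f^*T_Z$. So it is defined over the smooth stack $\fB$ of prestable curves with a vector bundle of rank $n$. We now work over $\fB$. The universal curve is then smooth, and its locus of nodes $\Xi$ is smooth of codimension two.

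\subsection{A cocycle}
Choose local frames $e$ of $L$ and $\vartheta$ of $\omega$. Near a smooth point $o$ of a fiber, write $\vartheta=dx$ for a formal coordinate with $x(o)=0$. Let $p_1,p_2$ be infinitesimally near points with coordinates $t_1,t_2$. Take $\xi=\cO(p_1-p_2)$, with local frame $\sigma=(x-t_2)/(x-t_1)$. Comparing $\cG$ and $\cG\otimes\xi^{-1}$ with $\cG(-p_1)$, we obtain the frame
$$\phi=(e\vartheta^{1-r}\sigma^r)(p_2)\otimes(e\vartheta^{1-r})(p_1)^{-1}\otimes\sigma(o)$$
of $\cE$ at $(o,\xi)$. It equals $1$ when $t_1=t_2$. Put $\delta=t_1-t_2$ and $\varsigma=t_1^2-t_2^2$. The expansion
$$s/\phi=S_0(s)+S_1(s)\,\delta+\tfrac12S_2(s)\,\delta^2+\tfrac12S_3(s)\,\varsigma$$
defines local sections $S_i$ of $\cV^\vee$. They extend across $\Xi$, since it has codimension two.

Change the frames to $ge$ and $k\vartheta=d\tilde x$. Let a prime denote $d/dx$, and put
$$u=g'/g,\qquad v=k'/k,\qquad w=u+av,\qquad\Sigma=v'-v^2/2.$$
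To second order we have
$$\ln\frac{\tilde x(t_1)-\tilde x(t_2)}{t_1-t_2}=\frac{\ln k(t_1)+\ln k(t_2)}2-\frac\Sigma{12}\delta^2.$$
Applying this to $\tilde\sigma/\sigma$ at $p_2$ and at $o$ gives
\begin{equation}\label{change}
\phi=\tilde\phi\cdot\exp\Big(w\delta+\frac{w'}2\varsigma-\frac\Sigma{12}(r\delta^2+\varsigma)\Big).
\end{equation}
Also $\tilde\delta=k(\delta+v\varsigma/2)$ and $\tilde\varsigma=k^2\varsigma$. Therefore
\begin{gather*}
k\tilde S_1=S_1+wS_0,\qquad k^2\tilde S_2=S_2+2wS_1+(w^2-r\Sigma/6)S_0,\\
k^2\tilde S_3=S_3-vS_1+(w'-vw-\Sigma/6)S_0.
\end{gather*}

Let $0\to\Omega_\pi\to\cP\to\cO\to0$ be the relative Atiyah extension of $L$. The frame $e$ gives a splitting $h$, with $\tilde h=h+u\vartheta$. Let $\cP^+$ be the pushout along $\Omega_\pi\subset\omega$. Since $\omega^2|_\Xi=\cO_\Xi$, we have
\begin{equation}\label{ext}
0\to\cP\otimes\omega\to\cP^+\otimes\omega\to\cO_\Xi\to0.
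\end{equation}
Consider the local section
$$\Theta=\big((S_2+2aS_3)\,\vartheta-2S_1h\big)\otimes\vartheta$$
of $\cP^+\otimes\omega\otimes\cV^\vee$. The formulas above and $r+2a=3$ give
$$\tilde\Theta-\Theta=\varphi\otimes S_0,\qquad\varphi=\big((2aw'-w^2-\Sigma/2)\,\vartheta-2wh\big)\otimes\vartheta.$$
The vector field dual to $\vartheta$ vanishes on $\Xi$, and hence so do $w,w',\Sigma$. So the cocycle $\varphi$ takes values in $\cP\otimes\omega$. With $\partial$ the connecting map of \eqref{ext} tensored with $\cV^\vee$, we have shown
\begin{equation}\label{key}
[\varphi]\otimes S_0=\partial\Psi,\qquad\Psi=\Theta|_\Xi\in H^0(\Xi,\cV^\vee).
\end{equation}

Over $M$ the bundle $L$ comes from $Z$, so the map $\Omega_\pi\otimes\omega\to\cG$ extends to $\cP\otimes\omega$. The extension is the differential of $Z\to B\mathbb G_m$, and it is compatible with Kodaira-Spencer maps. So we may apply $\nu$ to \eqref{key}.

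\begin{lemm}\label{bulk}
Up to a universal sign, $\nu([\varphi]\otimes S_0)$ is the first term of \eqref{eL1}.
\end{lemm}

\begin{proof}
By \eqref{nu} and Lemma \ref{hodge}, it suffices to identify the Kodaira-Spencer image of $[\varphi]$ in $H^1(\fB,\Omega^1)$. We compute on a smooth cover of $\fB$. Let $\hat\cP$ be the extension of $\cO^2$ by $\Omega_\cC$ given by the absolute Atiyah classes of $L$ and $\omega$, with local splittings $h$ and $h_\omega$. The image of a cocycle is found by lifting it to $\hat\cP\otimes\omega$, taking the coboundary, which lies in $\pi^*\Omega_\fB\otimes\omega$, and applying the trace.

Consider a line bundle with local splittings $h_i$. Put $\eta_{ij}=h_j-h_i$, and let $\bar\eta_{ij}$ be its image in $\omega$. The cochain $Q_{ij}=(h_i+h_j)\otimes\bar\eta_{ij}$ has coboundary $\eta_{ij}\otimes\bar\eta_{jk}-\eta_{jk}\otimes\bar\eta_{ij}$. So it represents $\pi_*(c_1^2)$. Substituting, we see that $\varphi$ lifts to
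$$-Q(L\otimes\omega^a)+\tfrac14Q(\omega)+\jmath\big((2aw-v/2)\vartheta\big),\qquad\jmath(\rho\vartheta)=(\rho h_\omega+d\rho)\otimes\vartheta.$$
The jet map $\jmath$ does not depend on the frames, and $(2aw-v/2)\vartheta$ is a cocycle. So the last term has zero coboundary, and $[\varphi]$ maps to $-\pi_*\big((L+a\omega)^2-\omega^2/4\big)$.
\end{proof}

\subsection{Contribution from the nodes}
Over $M$, ordering the two branches $o_1,o_2$ at the node $o$ gives the double cover $M'\times_{Z\times Z}Z$ of $\Xi$. Over this cover, the torsion of $\Omega_\pi\otimes\omega$ at $o$ is the conormal line $\mathcal N^\vee$ of $\Xi\to M$. Let $\LL'_\xi$ be defined like $\LL_\xi$, with this torsion divided out. It has rank zero. The torsion sequence and the normalization sequence give triangles
$$\mathcal N^\vee\otimes\xi_o^{-1}\to\LL_\xi\to\LL'_\xi,\qquad\quad\Omega_Z\otimes\xi_o^{-1}\to\LL_{M',\xi}\to\LL'_\xi.$$
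Here $\LL_{M',\xi}$ is the twist of $\LL_{M'}$ by the pullback of $\xi$ to the normalization. The first triangle identifies $\det\LL'_\xi$ with $K_\Xi\otimes\cE|_\Xi$.

The torsion $\mathcal N^\vee$ is the Tor term in the restriction of \eqref{ext} to the nodal fibers. So under duality for $\Xi\to\cC$, the extension class of \eqref{ext} corresponds to the first arrow of the first triangle. By \eqref{cone}, up to a universal sign,
\begin{equation}\label{res}
\nu(\partial\Psi)=\tr_\Xi\Psi\big(\kappa(1)\big),\qquad\kappa(1)\in H^0(\det\LL'_\xi).
\end{equation}

Let $\xi_\zeta$ be the line bundle whose pullback to the normalization has a frame $\epsilon$ with $\epsilon(o_2)=\zeta\epsilon(o_1)$. Trivialize its fiber at $o$ by $\epsilon(o_2)$. Then $\LL'_{\xi_\zeta}$ is the cone of
$$\zeta^{-1}d\ev_1-d\ev_2\colon\Omega_Z\to\LL_{M'}.$$
Its determinant does not depend on $\zeta$, and this gives a frame $\phi_0$ of $\cE$ along the family $\xi_\zeta$. The class of the diagonal is the class $\eta$ of Lemma \ref{hodge} for $Z\subset Z\times Z$. It is defined by the top exterior power of $(1,-1)\colon\Omega_Z\to\Omega_Z\oplus\Omega_Z$. So \eqref{cone}, base change and Lemma \ref{hodge} give
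\begin{equation}\label{diag}
\tr_{M'\times_{Z\times Z}Z}\big(\kappa(1)/\phi_0\big)=\sum_p\zeta^{-p}\int_{[M']^\vir}[\Delta]_p.
\end{equation}

\begin{lemm}\label{node}
We have $\Psi(s)=\big((\zeta\partial_\zeta+\frac n2)^2-\frac14\big)(s/\phi_0)\big|_{\zeta=1}$.
\end{lemm}

\begin{proof}
Both sides are defined over $\fB$, where $\Xi$ is reduced. So it suffices to treat a single nodal curve. Let $x$ be a coordinate on the first branch, vanishing at $o_1$. Consider a smooth point $x=x_0$ of this branch. Let $\phi$ be the frame attached to $(e,dx/x)$, so that $x(p_i)=x_0\exp t_i$. Let $\tilde\phi$ be the frame attached to $(e/x,dx)$. For this change of frames, $u=-1$, $v=1$ and $\Sigma=-\frac12$. By \eqref{change},
$$\phi=\tilde\phi\cdot\exp\Big(\big(1-\frac n2\big)\delta+\frac{r\delta^2+\varsigma}{24}\Big).$$

Now let $x_0\to0$, and put $\zeta=\exp\delta$. The frame $\tilde\sigma=(x-x(p_2))/(x-x(p_1))$ has the value $\zeta^{-1}$ at $o_1$, and tends to $1$ elsewhere. So $\xi$ tends to $\xi_\zeta$.

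Let $\tilde\omega$ be the dualizing sheaf of the normalization. The complex whose pushforward is $\LL_{M'}$ has determinant $L\otimes\tilde\omega^{1-r}(o_1+o_2)$, and $(e/x)dx^{1-r}$ is a frame of this at $o_1$. So the first two factors of $\tilde\phi$ tend to the identification $\det\LL_{M',\xi_\zeta}=\det\LL_{M'}$. The last factor tends to $\epsilon(o_1)=\zeta^{-1}\epsilon(o_2)$. Thus $\tilde\phi$ tends to $\zeta^{-1}\phi_0$, and at the node
$$s/\phi=\zeta^{n/2}\,(s/\phi_0)\,\exp\Big(-\frac{r\delta^2+\varsigma}{24}\Big).$$
Reading off $S_2+2aS_3$, and using $(r+2a)/12=\frac14$, we obtain the lemma.
\end{proof}

\subsection{Completion of the proof}
Apply $\nu$ to \eqref{key}. By Lemma \ref{bulk}, \eqref{res}, \eqref{diag} and Lemma \ref{node}, the two terms of \eqref{eL1} agree up to a sign which does not depend on $Z$ or $\beta$.

To fix the sign, let $\beta$ be the exceptional curve of the blow-up of $\PP^2$ at a point. The class $c_1(Z)^2$ restricts to zero on this curve, so \eqref{first} and \eqref{second} apply with $F$ replaced by $c_1(Z)$. We have $\mathsf B=-\frac12$, $\mathsf C=-\frac1{24}$, $\mathsf D=0$ and $\str(\mu^2\Gamma_\beta)=0$. The two terms are $-\frac{13}{96}$ and $\frac{13}{96}$. So the sign is as stated, and Theorem \ref{L1} follows.\qed

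\end{document}
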